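\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sk}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title[Parabolic equations with gradient activation]{H\"older estimates for parabolic equations that hold only where the gradient is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior H\"older estimates in space for viscosity solutions of parabolic equations with measurable coefficients that are imposed only where the spatial gradient exceeds a threshold. Nothing is assumed in the remaining region, where the solution may move at arbitrary speed. This gives a parabolic version of the theorem of Imbert and Silvestre, a problem left open in their paper, and it covers diffusions that scale like $|Du|^q$ for every $q\ge0$. The weak Harnack inequality is false in this class. We replace it by a measure estimate for chains of three contact points, none of which can have a small gradient. We also obtain Harnack inequalities and, under a mild condition at small gradients, H\"older continuity in time.
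\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with evolution models in which diffusion is switched on by the size of the gradient. The equations we have in mind are
\begin{equation}\label{model}
u_t=|Du|^q\big(a_{ij}(x,t)\partial_{ij}u+b(x,t)\cdot Du\big)+f(x,t)\quad\text{in }\{|Du|>\kappa\}.
\end{equation}
Here $q\ge0$, $\kappa\ge0$, $Du$ is the spatial gradient, $b$ and $f$ are bounded, and the matrix $(a_{ij})$ is uniformly elliptic, with no continuity assumed. We call $\{|Du|\le\kappa\}$ the dormant region. It depends on the solution, and no equation is prescribed in it. Gradient thresholds occur in porous media \cite{Pas}, in congested transport \cite{BCS,CF} and in models of superconductivity \cite{CS}.

The stationary theory rests on a theorem of Imbert and Silvestre \cite{IS}: the H\"older estimate and the Harnack inequality of Krylov and Safonov \cite{KS} remain true when an elliptic equation holds only at large gradients. Other proofs and extensions are due to Mooney \cite{M1} and Phan \cite{Ph}. For the equation $(|Du|-\kappa)_+^qF(D^2u)=f$, Ara\'ujo, Sobral and Teixeira \cite{AST} proved Lipschitz bounds and the continuity of $(|Du|-\kappa)_+$.

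Imbert and Silvestre note in their introduction that they were unable to obtain a satisfactory parabolic version of their results. The closest parabolic results we know of both use the equation at points where $Du$ is small. The preprint \cite{ST} treats uniformly parabolic equations that hold where the \emph{space-time} gradient is large, so the equation is still in force wherever $u$ moves quickly. Arya and Julin \cite{AJ} proved intrinsic Harnack inequalities and H\"older continuity for $q>0$ when the equation holds everywhere.

There is a real obstruction to a parabolic theory. Every continuous function of $t$ alone solves \eqref{model}. Hence there is no modulus of continuity in time, and the growth lemma and the weak Harnack inequality are false. Subtracting a function of time does not remove the difficulty, since a flat part of the graph can rise at any speed while another part stays almost at rest; see Subsection \ref{sharp}.

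Our main result, Theorem \ref{holder}, says that regularity in space survives. Every solution of \eqref{model} in the unit cylinder satisfies, in the interior,
\[
|u(x,t)-u(y,t)|\le C\Big(1+\kappa+\|u\|_\infty+\|f\|_\infty^{\frac1{1+q}}\Big)|x-y|^\alpha .
\]
The constants $\alpha>0$ and $C$ depend only on dimension, ellipticity, $\|b\|_\infty$ and $q$. No hypothesis is made in the dormant region. The case $q=0$ is the parabolic counterpart of the class studied in \cite{IS}. To our knowledge the estimate is new even for $q=\kappa=0$.

Three further estimates follow. For $q=0$, still with no hypothesis in the dormant region, bounded nonnegative solutions satisfy a Harnack inequality on each time slice (Theorem \ref{slice}). If in the dormant region $|u_t|$ is bounded by a multiple of $1+|D^2u|$, which requires no ellipticity, then for all $q\ge0$ solutions are H\"older continuous in time and satisfy an intrinsic Harnack inequality (Theorems \ref{time} and \ref{harnack}).

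We now describe the proof of the main result. If the estimate fails for a small exponent $\alpha$, we rescale around a pair of points that maximizes a H\"older quotient, in the spirit of \cite{Sim}. This produces two supersolutions $v$ and $w$. Each is small somewhere, but $w(x,t)+v(y,t)$ is large when $x$ is close to $y$. We then minimize a function of three points: a point $x$ where $w$ is small, a point $y$ where $v$ is small, and a point $z$ where $w$ has an intermediate size. The gradients at $x$ and $y$ cannot be small because $x$ and $y$ stay apart, and the gradient at $z$ stays above the threshold because $z$ and $y$ stay apart. So the equation applies at all three points, and the minimum value cannot decrease quickly in time. Being bounded, it cannot increase quickly for most of the time either. This bounds the three Hessians, and the area formula shows that the points $z$ fill a set of definite measure. Repeating the argument for many disjoint ranges of values of $w$ gives a contradiction.

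Doubling variables so as to keep the gradient large goes back to Ishii and Lions \cite{IL}, and is the method of the Lipschitz bound in \cite{AST}. Measuring contact sets by the area formula is due to Cabr\'e \cite{Cab} and Savin \cite{Sav}. Placing the vertex of a test function where the supersolution is large is the idea of \cite{IS}. The new point here is that the vertex $y$ is itself a contact point, so that it moves with the solution. No covering lemma is used; a different argument with this feature, for uniformly elliptic equations, is in \cite{M2}. The exponent $\alpha$ we obtain is very small, and we do not treat the singular range $q<0$.

Section \ref{prelim} contains the definitions and the area formula for contact points. Section \ref{space} proves the H\"older estimate in space. Section \ref{further} proves the Harnack inequalities and the estimate in time. Section \ref{appl} discusses model equations and an example.

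\section{Preliminaries}\label{prelim}

We write $B_r(x)$ for open balls in $\R^n$, $B_r=B_r(0)$ and $Q_r=B_r\times(-r^2,0)$. The symbols $D$ and $D^2$ denote spatial derivatives. Fix $0<\lambda\le\Lambda$ and $q\ge0$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,q$. The letters $c$ and $C$ denote positive universal constants that may change from line to line.

For a symmetric matrix $X$, let $|X|$ be the sum of the absolute values of its eigenvalues, and let
\[
\M^-(X)=\inf\{\tr(AX):\lambda I_n\le A\le\Lambda I_n\}.
\]
This operator is superadditive, $\M^-(X)\ge-\Lambda|X|$, and $\M^-(X)=\lambda\tr X$ if $X\ge0$. As in \cite{IS}, we express \eqref{model} through extremal inequalities. The terminology is adapted from \cite{AST}.

\begin{definition}\label{def}
A continuous function $u$ on an open subset of $\R^{n+1}$ is a $\kappa$-grad supersolution if, whenever $\varphi\in C^2$ touches $u$ from below at a point where $|D\varphi|>\kappa$, we have at that point
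\begin{equation}\label{super}
\varphi_t\ge|D\varphi|^q\big(\M^-(D^2\varphi)-\Lambda|D\varphi|\big).
\end{equation}
We write $u\in\Sk(\kappa)$ if both $u$ and $-u$ are $\kappa$-grad supersolutions.
\end{definition}

The source $f$ in \eqref{model} is absorbed by the last term of \eqref{super}, after enlarging $\Lambda$ and replacing $\kappa$ by $\kappa+\|f\|_\infty^{1/(1+q)}$. The following smaller class is needed only for Theorems \ref{time} and \ref{harnack}.

\begin{definition}\label{defstar}
We write $u\in\Sk^*(\kappa)$ if $u\in\Sk(\kappa)$ and, whenever $\varphi\in C^2$ touches $u$ or $-u$ from below at a point where $|D\varphi|\le\kappa$, we have $\varphi_t\ge-\Lambda\kappa^q(|D^2\varphi|+\kappa)$ at that point. Here $0^0=1$.
\end{definition}

\begin{remark}\label{scaling}
Both classes grow with $\kappa$ and are invariant under the addition of constants. If $u\in\Sk(\kappa)$, $0<r\le1$ and $a>0$, then
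\[
\tilde u(x,t)=a^{-1}u\big(x_0+rx,\ t_0+r^{2+q}a^{-q}t\big)
\]
belongs to $\Sk(\kappa r/a)$. The same holds for $\Sk^*$.
\end{remark}

We use the following standard facts; see \cite{CaSi,CIL}. Semiconcavity is always local and refers to the variables $(x,t)$. It is preserved by sums, by composition with smooth increasing functions, and by minima of uniformly semiconcave families. A semiconcave function is locally Lipschitz and has a second order Taylor expansion at almost every point. We call such points \emph{regular}. The inf-convolutions in $(x,t)$ of a $\kappa$-grad supersolution are semiconcave, lie below it and converge to it locally uniformly. By translation invariance they are $\kappa$-grad supersolutions in slightly smaller domains. A semiconcave $\kappa$-grad supersolution satisfies \eqref{super} pointwise at every regular point where its gradient has norm greater than $\kappa$.

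Next we record the area formula for contact points. Let $P$ be semiconcave in an open set $\mathcal O\subset\R^{n+1}$, and let $\psi(\zeta)$ be a positive multiple of $|\zeta|^2$ or of $\log|\zeta|$. We say that $(z,t)\in\mathcal O$ is a \emph{contact point with vertex $y$} if $P(\cdot,t)+\psi(\cdot-y)$ has a local minimum at $z$. For the logarithmic kernel we require $z\ne y$. Let $\mathcal C$ be the set of contact points.

\begin{lemma}\label{area}
Each contact point $(z,t)$ has a unique vertex $y$. The vertex map $\mathcal Y(z,t)=(y,t)$ satisfies, for every measurable $E\subset\mathcal C$,
\[
|\mathcal Y(E)|\le\int_E\frac{\det\big(D^2P(z,t)+D^2\psi(z-y)\big)}{|\det D^2\psi(z-y)|}\,dz\,dt .
\]
In particular, $\mathcal Y$ maps null sets to null sets.
\end{lemma}

\begin{proof}
At a contact point the semiconcave function $P(\cdot,t)$ is touched from below by a smooth function. So it is differentiable there, and $DP(z,t)=-D\psi(z-y)$. The map $D\psi$ is a diffeomorphism of $\R^n$, or of $\R^n\setminus\{0\}$. Hence $y=z-(D\psi)^{-1}(-DP(z,t))$.

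Let $\mathcal C_j$ consist of the contact points of norm at most $j$, at distance at least $2/j$ from $\partial\mathcal O$, for which $z$ is a minimum point over $\overline B_{1/j}(z)$ and $|z-y|\le j$. In the logarithmic case require also $|z-y|\ge2/j$. These sets are compact and increase to $\mathcal C$, and $\mathcal Y$ is continuous on each of them.

At points of $\mathcal C_j$, the function $P(\cdot,t)$ is touched from both sides by paraboloids of bounded opening. Therefore $DP(\cdot,t)$ is Lipschitz on each time slice of $\mathcal C_j$, with derivative $D^2P$ almost everywhere; see \cite[Section 3.2]{IS}. It follows that $z\mapsto y$ is Lipschitz on the slice, with derivative $(D^2\psi)^{-1}(D^2P+D^2\psi)$. The matrix $D^2P+D^2\psi$ is nonnegative by minimality. The area formula and Fubini's theorem give the inequality for relatively open subsets of $\mathcal C_j$. Outer regularity extends it to measurable subsets, and we let $j\to\infty$.
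\end{proof}

\section{H\"older estimates in space}\label{space}

In this section we prove the main result of the paper.

\begin{theorem}\label{holder}
There are universal constants $\alpha\in(0,1)$ and $C$ with the following property. Let $u\in\Sk(\kappa)$ in $Q_1$, and set
\[
S=1+\kappa+\sup_{-1<t<0}\ \osc_{B_1}u(\cdot,t).
\]
Then
\[
|u(x,t)-u(y,t)|\le CS|x-y|^\alpha\qquad\text{for all }x,y\in B_{1/2},\ -\tfrac14<t<0 .
\]
\end{theorem}

When $q=0$, the term $1$ in $S$ can be removed by applying the theorem to large multiples of $u$. We will deduce the theorem from the following statement about pairs of supersolutions.

\begin{proposition}\label{pair}
There are universal constants $R>1$, $N>1$ and $\kappa_0\in(0,1)$ such that no pair $v,w$ of semiconcave $\kappa_0$-grad supersolutions in a neighborhood of $\overline B_R\times[-1,0]$ satisfies both
\begin{equation}\label{H1}
v(0,0)\le0,\qquad w(x_*,0)\le0\quad\text{for some }x_*\in\partial B_1,
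\end{equation}
and, for all $x,y\in\overline B_R$ and $t\in[-1,0]$,
\begin{equation}\label{H2}
w(x,t)+v(y,t)\ge N\big(1-|x-y|^{1/N}\big)-2 .
\end{equation}
\end{proposition}

We fix the numbers
\[
h=e^{-12},\qquad\beta=\frac{h^2}{100},\qquad R_1=5+\frac{25}h,\qquad\rho=2R_1+1,\qquad R=4\rho .
\]
Until the end of Subsection \ref{proofpair}, we suppose that $v,w$ is a pair satisfying \eqref{H1} and \eqref{H2}, with $N>12$ and $\kappa_0<h/6$. The values of $N$ and $\kappa_0$ will be chosen last. \emph{None of the constants $c,C$ below depends on them.}

We have $N(r^{1/N}-1)\le r-1$ for $r\ge0$, and $N(1-r^{1/N})\ge\frac12\min\{\log(1/r),N\}$ for $0\le r\le1$. So \eqref{H2} gives
\begin{equation}\label{low}
w(x,t)+v(y,t)\ge-1-|x-y|,
\end{equation}
and, for $0<L<N/2$,
\begin{equation}\label{sep}
w(x,t)+v(y,t)\le L-2\quad\Longrightarrow\quad|x-y|\ge e^{-2L}.
\end{equation}

\subsection{Two contact points}

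Put $U=e^w$ and $V=e^v$. For an open interval $I\subset(-1,0)$, let
\[
\Omega_I=\{(y,t)\in B_{R_1+1}\times I:\ v(y,t)<2\}.
\]
A semiconcave function $\Phi$ on $\Omega_I$ is called \emph{admissible} if
\begin{equation}\label{adm}
0\le\Phi\le1,\qquad|D\Phi|\le h,\qquad D^2\Phi\le I_n,\qquad\Phi_t\ge-1\qquad\text{a.e. in }\Omega_I .
\end{equation}
Given such a function, let $V_\Phi=\min\{V+\Phi,7\}$ in $\Omega_I$, and $V_\Phi=7$ in the rest of $B_{R_1+1}\times I$. Since $e^2>7$, the function $V_\Phi$ is semiconcave. Define
\begin{align*}
H(x,t)&=\min_{|y|\le R_1}\big\{V_\Phi(y,t)+|x-y|^2\big\},\\
\Gamma_\Phi(p,t)&=\min_{|x|\le R_1}\big\{U(x,t)+H(x,t)+\beta|x-p|^2\big\}.
\end{align*}
Both functions are nonnegative and semiconcave, and $D^2H\le2I_n$. We call $(x,y)$ a \emph{minimizing pair} for $(p,t)$ if $x$ attains the second minimum and $y$ attains the first one at this $x$.

\begin{lemma}\label{two}
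Let $\Phi$ be admissible, and assume $\Gamma_\Phi\le6$ in $B_1\times I$. Then for almost every $(p,t)\in B_1\times I$ and every minimizing pair $(x,y)$, the following hold. The point $(x,t)$ is regular for $w$ and $H$. The point $(y,t)$ lies in $\Omega_I$, is regular for $v$ and $\Phi$, and satisfies \eqref{adm}. Finally,
\begin{equation}\label{gammat}
\partial_t\Gamma_\Phi(p,t)\ge c\big(|D^2U(x,t)|+|D^2V(y,t)|\big)+\Phi_t(y,t)-C .
\end{equation}
\end{lemma}

\begin{proof}
Let $(x,y)$ be a minimizing pair. Since $\Gamma_\Phi\le6$, we have $(y,t)\in\Omega_I$, $V_\Phi=V+\Phi$ near $(y,t)$, and
\[
U(x,t)\le6,\qquad V(y,t)\le6,\qquad|x-y|<3,\qquad|x-p|<25/h .
\]
In particular $x,y\in B_{R_1}$. By \eqref{low}, both $U(x,t)$ and $V(y,t)$ are at least $e^{-6}$. By \eqref{sep} with $L=6$, we have $|x-y|\ge h$.

The point $(x,t)$ is a contact point of $U+H$, with kernel $\beta|\zeta|^2$ and vertex $p$. The point $(y,t)$ is a contact point of $V_\Phi$, with kernel $|\zeta|^2$ and vertex $x$. Denote the two vertex maps by $\mathcal Y_1$ and $\mathcal Y_2$, so that
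\begin{equation}\label{chain}
(p,t)=\mathcal Y_1(x,t),\qquad(x,t)=\mathcal Y_2(y,t).
\end{equation}
Both maps send null sets to null sets. This proves the assertions about $(x,t)$ and $(y,t)$.

We may also assume that $\Gamma_\Phi$ is differentiable at $(p,t)$. Keeping $x$ and $y$ fixed and varying the time gives a function that touches $\Gamma_\Phi(p,\cdot)$ from above at $t$. Hence
\begin{equation}\label{envelope}
\partial_t\Gamma_\Phi(p,t)=U_t(x,t)+V_t(y,t)+\Phi_t(y,t).
\end{equation}
Minimality in $x$ and in $y$ gives
\begin{align*}
DU(x,t)&=-2(x-y)-2\beta(x-p),& D^2U(x,t)&\ge-3I_n,\\
DV(y,t)&=2(x-y)-D\Phi(y,t),& D^2V(y,t)&\ge-3I_n .
\end{align*}
Since $2\beta|x-p|\le h/2$ and $|D\Phi|\le h$, the norms of both gradients lie in $[h,7]$. So $|Dw(x,t)|$ and $|Dv(y,t)|$ lie in $[h/6,7e^6]$, and \eqref{super} applies at both points. At $(x,t)$ it gives
\[
U_t\ge|Dw|^q\Big(\M^-\Big(D^2U-\frac{DU\otimes DU}U\Big)-\Lambda|DU|\Big)\ge c|D^2U|-C .
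\]
The same inequality holds for $V$ at $(y,t)$. Inserting both in \eqref{envelope} proves \eqref{gammat}.
\end{proof}

The first consequence is that the two small values in \eqref{H1} persist backward in time. Note that $\Gamma_0$, the function corresponding to $\Phi=0$, is defined and Lipschitz on $\overline B_1\times[-1,0]$.

\begin{lemma}\label{persist}
There is a universal $T\in(0,1]$ such that $\Gamma_0\le5$ in $\overline B_1\times[-T,0]$.
\end{lemma}

\begin{proof}
Taking $x=x_*$ and $y=0$ gives $\Gamma_0(p,0)\le3+4\beta\le4$. Let $T^*\in(0,1]$ be the largest number such that $\Gamma_0\le5$ in $\overline B_1\times[-T^*,0]$. By Lemma \ref{two}, $\partial_t\Gamma_0\ge-C$ almost everywhere in this set. Thus $\Gamma_0(p,t)\le4+C|t|$ there, and so $T^*\ge\min\{1,1/C\}$.
\end{proof}

From now on $I=(-T,0)$ and $\Omega=\Omega_I$. The next lemma replaces the parabolic measure estimate. It says that no admissible function can increase quickly on almost all of $\Omega$, however irregular this set may be.

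\begin{lemma}\label{anchor}
There are universal constants $c_0,C_0>0$ such that every admissible $\Phi$ satisfies
\[
\big|\{(y,t)\in\Omega:\ \Phi_t(y,t)\le C_0\}\big|\ge c_0 .
\]
\end{lemma}

\begin{proof}
We have $0\le\Gamma_\Phi\le\Gamma_0+1\le6$ in $B_1\times I$. By \eqref{gammat} and \eqref{adm}, $\partial_t\Gamma_\Phi\ge-C$ almost everywhere. On the other hand, $\int_I\partial_t\Gamma_\Phi(p,t)\,dt\le6$ for almost every $p$. By Chebyshev's inequality, there is a set $G\subset B_1\times I$ with $|G|\ge T|B_1|/2$ on which $\partial_t\Gamma_\Phi\le C$ and the conclusions of Lemma \ref{two} hold.

Let $(x,y)$ be a minimizing pair for $(p,t)\in G$. By \eqref{gammat} and \eqref{adm},
\[
\Phi_t(y,t)\le C_0,\qquad|D^2U(x,t)|+|D^2V(y,t)|\le C .
\]
Since $D^2H\le2I_n$ and $D^2\Phi\le I_n$, the Jacobians in Lemma \ref{area} for $\mathcal Y_1$ at $(x,t)$ and for $\mathcal Y_2$ at $(y,t)$ are at most a universal constant $C'$.

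Let $E_2$ be the set of contact points of $V_\Phi$ in $\Omega$ where $\Phi_t\le C_0$ and the Jacobian of $\mathcal Y_2$ is at most $C'$. Let $E_1$ be the set of contact points of $U+H$ in $\mathcal Y_2(E_2)$ where the Jacobian of $\mathcal Y_1$ is at most $C'$. By \eqref{chain}, $G\subset\mathcal Y_1(E_1)$. Lemma \ref{area} gives $|G|\le C'|E_1|\le(C')^2|E_2|$.
\end{proof}

\subsection{The third contact point}

By Lemma \ref{persist}, for each $t\in I$ there are points $x_t,y_t\in B_{R_1}$ with $w(x_t,t)<2$ and $v(y_t,t)<2$. Using \eqref{low} with $y=y_t$, we see that
\[
W:=w+2R+4>1\qquad\text{in }\overline B_R\times I .
\]
Set $Z=W+\log W$ and $K_0=4R+12$. Then $W\le Z\le2W$, and
\begin{equation}\label{competitor}
Z(x_t,t)\le K_0,\qquad|x_t-y|\le\rho\quad\text{for all }(y,t)\in\Omega .
\end{equation}
If $(y,t)\in\Omega$ and $z\in\overline B_R$, then $w(z,t)+v(y,t)\le W(z,t)-2$. So \eqref{sep} gives
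\begin{equation}\label{sepz}
|z-y|\ge e^{-2W(z,t)}\qquad\text{whenever }W(z,t)<N/2 .
\end{equation}
Note also that $|DZ|/2\le|Dw|\le|DZ|$. At a regular point of $w$ where $|DZ|>2\kappa_0$, the chain rule and \eqref{super} give
\begin{equation}\label{eqZ}
Z_t\ge|Dw|^q\Big(\M^-(D^2Z)+\frac{\lambda|DZ|^2}{4W^2}-\Lambda|DZ|\Big).
\end{equation}
The positive term comes from the logarithm. It will force $W$ to be large at the third contact point.

\begin{lemma}\label{levels}
Let $C_1=2\rho^2$. There are universal constants $c_1>0$ and $K_1\ge2K_0$ with the following property. For each $K\ge K_1$ there is $\bar\kappa(K)>0$, depending only on $K$ and universal constants, such that if $N>2C_1K$ and $\kappa_0\le\bar\kappa(K)$, then
\[
\Big|\Big\{(z,t)\in B_R\times I:\ \tfrac17\log K\le W(z,t)\le C_1K\Big\}\Big|\ge c_1 .
\]
\end{lemma}

In both cases below we take $K\ge2K_0$ and find a set of measure at least $c_1$ on which
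\begin{equation}\label{goal}
W\le C_1K\qquad\text{and}\qquad K\le Ce^{6W}.
\end{equation}
This proves the lemma, with $K_1=\max\{2K_0,C^7\}$.

\begin{proof}[Proof of Lemma \ref{levels} for $q=0$]
For $(y,t)\in\Omega$, define the semiconcave function
\[
\Psi(y,t)=\min_{z\in\overline B_R}\big\{K^{-1}Z(z,t)+|z-y|^2\big\}.
\]
By \eqref{competitor}, $0\le\Psi\le1+\rho^2\le C_1$. Let $z$ be a minimizer and $d=|z-y|$. Then $d<2\rho$, so $z\in B_R$. Also $W(z,t)\le C_1K<N/2$, so \eqref{sepz} applies. Minimality gives
\[
|DZ(z,t)|=2Kd\ge2e^{-2C_1K}>2\kappa_0,
\]
provided $\bar\kappa(K)$ is small.

By Lemma \ref{area}, for almost every $(y,t)\in\Omega$ the point $(z,t)$ is regular for $w$. At such a point $A:=K^{-1}D^2Z(z,t)+2I_n\ge0$. As in \eqref{envelope}, $\Psi_t(y,t)=K^{-1}Z_t(z,t)$ almost everywhere, and \eqref{eqZ} yields
\begin{equation}\label{psit0}
\Psi_t(y,t)\ge\lambda\tr A+\frac{\lambda Kd^2}{W(z,t)^2}-C .
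\end{equation}
Moreover $|D\Psi|\le4\rho$ and $D^2\Psi\le2I_n$. Hence a small universal multiple of $\Psi$ is admissible.

By Lemma \ref{anchor}, $\Psi_t\le C$ on a subset of $\Omega$ of measure at least $c_0$. For almost every point of this subset, \eqref{psit0} and \eqref{sepz} show that at the contact point $(z,t)$
\[
\tr A\le C,\qquad K\le CW^2d^{-2}\le Ce^{6W}.
\]
The Jacobian of the vertex map there is $2^{-n}\det A\le C$. By Lemma \ref{area}, the set where \eqref{goal} holds has measure at least $c_0/C$.
\end{proof}

When $q>0$, the diffusivity at $z$ depends on the gradient there, and the test function must compensate for it. We use a family of test functions indexed by a level $k$, and average over $k$.

\begin{proof}[Proof of Lemma \ref{levels} for $q>0$]
Let $m=2+q$ and $\delta=\min\{q,1\}$. For $s>0$ put
\[
g(s)=s^{-\delta}(1+s)^{\delta-q},\qquad\ell(s)=-\frac{g'(s)}{g(s)}=\frac\delta s+\frac{q-\delta}{1+s}.
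\]
Both functions are strictly decreasing, and
\begin{equation}\label{gprop}
\begin{gathered}
\frac\delta s\le\ell(s)\le\frac qs,\qquad|\ell'|\le C\ell^2,\qquad g(s)\le1+\frac1s,\\
g(s/2)\le2^qg(s),\qquad s^qg(s)=\Big(\frac s{1+s}\Big)^{q-\delta}\le1 .
\end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 1: the test functions.}
For $k\in[K,2K]$ and $(y,t)\in\Omega$, define
\[
\Psi_k(y,t)=\inf\big\{|z-y|^m\,g(k-Z(z,t)):\ z\in\overline B_R,\ Z(z,t)<k\big\}.
\]
For a competitor $z$ we write $d=|z-y|$ and $s=k-Z(z,t)\in(0,k)$. Every competitor has $W(z,t)<2K<N/2$, so $d\ge e^{-4K}$ by \eqref{sepz}. Using also the competitor $x_t$, we obtain
\begin{equation}\label{psibounds}
e^{-CK}\le e^{-4mK}g(2K)\le\Psi_k\le\rho^mg(k/2)\le\rho^m .
\end{equation}
Since $g(s)\to\infty$ as $s\to0$, the infimum is attained, and every minimizer has $s\ge s_*$ for some $s_*=s_*(K)>0$. A minimizer also satisfies $d^mg(k)\le\rho^mg(k/2)$. Thus $d<2\rho$ and $z\in B_R$.

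For $(y,t)$ near a given $(y_0,t_0)\in\Omega$, the minimization can be restricted to the compact set $\{z\in\overline B_R:Z(z,t_0)\le k-s_*/2\}$, on which $s\ge s_*/4$. Therefore the functions $\Psi_k$ are semiconcave and locally Lipschitz in $\Omega$, uniformly in $k$, and they depend continuously on $k$. Their average
\[
\Psi=\frac1K\int_K^{2K}\Psi_k\,dk
\]
is semiconcave, and $0\le\Psi\le\rho^m$.

\smallskip
\noindent\emph{Step 2: spatial derivatives.}
Fix $(y,t)\in\Omega$. The function $k\mapsto\log\Psi_k(y,t)$ is nonincreasing. Where it is differentiable, its derivative equals $-\ell(s)$ for every minimizer. So all minimizers then have the same value $s=s_k(y,t)$, and this value is a measurable function of $(k,y,t)$. By \eqref{gprop} and \eqref{psibounds},
\begin{equation}\label{slope}
\frac1K\int_K^{2K}\frac{dk}{s_k(y,t)}\le\frac1{\delta K}\log\frac{\Psi_K(y,t)}{\Psi_{2K}(y,t)}\le C .
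\end{equation}
We use a minimizer for $y$ as a competitor for $y\pm\zeta$. Since $m>2$ and $d<2\rho$, for small $\zeta$ this gives
\begin{align*}
\Psi_k(y+\zeta,t)-\Psi_k(y,t)&\le Cg(s_k)|\zeta|,\\
\Psi_k(y+\zeta,t)+\Psi_k(y-\zeta,t)-2\Psi_k(y,t)&\le Cg(s_k)|\zeta|^2 .
\end{align*}
Average in $k$, using $g(s)\le1+1/s$ and \eqref{slope}. We conclude that $|D\Psi|\le C$ and $D^2\Psi\le CI_n$ almost everywhere in $\Omega$.

\smallskip
\noindent\emph{Step 3: the time derivative.}
Fix $k$, and let $P=\log g(k-Z)$, which is semiconcave in $\{Z<k\}$. If $z$ is a minimizer for $(y,t)$, then $(z,t)$ is a contact point of $P$ with kernel $\psi(\zeta)=m\log|\zeta|$ and vertex $y$. By Lemma \ref{area}, for almost every $(y,t)\in\Omega$ this point is regular for $w$. At $(z,t)$ we then have
\[
|DP|=\frac md,\qquad A:=d^2\big(D^2P+D^2\psi(z-y)\big)\ge0 .
\]
The eigenvalues of $D^2\psi(z-y)$ are $\pm m/d^2$. With $\ell=\ell(s)$, the chain rule gives
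\[
DP=\ell\,DZ,\qquad P_t=\ell Z_t,\qquad\ell\,D^2Z=D^2P+\frac{\ell'}{\ell^2}DP\otimes DP .
\]
In particular $s/d\le|DZ|\le Cs/d$. So $|DZ|\ge s_*/(2\rho)>2\kappa_0$ if $\bar\kappa(K)$ is small. Multiplying \eqref{eqZ} by $\ell$ and using \eqref{gprop}, we find
\[
P_t\ge\frac{|Dw|^q}{d^2}\Big(\lambda\tr A+\frac{cs}{W^2}-C\Big).
\]
Now $\partial_t\Psi_k(y,t)=d^mg(s)P_t(z,t)$ almost everywhere, and $d^{m-2}g(s)|Dw|^q$ lies between two universal multiples of $s^qg(s)$. Therefore, for almost every $(y,t)\in\Omega$,
\begin{equation}\label{psitq}
\partial_t\Psi_k(y,t)\ge c\Big(\frac s{1+s}\Big)^{q-\delta}\Big(\tr A+\frac s{W(z,t)^2}\Big)-C .
\end{equation}
By Fubini's theorem, $\Psi_t=K^{-1}\int_K^{2K}\partial_t\Psi_k\,dk\ge-C$ almost everywhere.

\smallskip
\noindent\emph{Step 4: conclusion.}
By the previous steps, a small universal multiple of $\Psi$ is admissible. Lemma \ref{anchor} gives a subset of $\Omega$ of measure at least $c_0$ on which $\Psi_t\le C$. On this subset, by \eqref{slope}, the average over $k$ of $\partial_t\Psi_k+1/s_k$ is at most $C$. The same quantity is at least $-C$ by \eqref{psitq}. Chebyshev's inequality and Fubini's theorem now give one value of $k$ and a set of measure at least $c_0/2$ on which
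\[
\partial_t\Psi_k\le C\qquad\text{and}\qquad s_k\ge c .
\]
For almost every point of this set, \eqref{psitq} shows that $\tr A\le C$ and $s\le CW^2$ at the contact point. Hence
\[
K\le k=s+Z\le CW^2\qquad\text{and}\qquad W<2K
\]
there, so \eqref{goal} holds. The Jacobian of the vertex map is $m^{-n}\det A\le C$, and Lemma \ref{area} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pair}}\label{proofpair}

Choose an integer $J>|B_R|/c_1$. Starting from $K_1$, choose $K_1<K_2<\dots<K_J$ such that $\frac17\log K_{j+1}>C_1K_j$. Then fix $N>2C_1K_J$, and fix $\kappa_0\in(0,h/6)$ smaller than $\bar\kappa(K_1),\dots,\bar\kappa(K_J)$. All these choices are universal.

If a pair $v,w$ existed, Lemma \ref{levels} would give $J$ disjoint subsets of $B_R\times(-1,0)$, each of measure at least $c_1$. This contradicts the choice of $J$.\qed

\subsection{Concluding the proof of Theorem \ref{holder}}

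Let $\alpha=1/N$, and assume $S<\infty$. Fix $\eta>0$ and $t_1\in(-\frac14,0)$. For $x,y\in\overline B_{3/4}$ and $t\in[-\frac34,t_1]$, put
\[
\mathsf d(x,y,t)=\min\big\{\tfrac34-|x|,\ \tfrac34-|y|,\ \tfrac34+t\big\},
\]
and let
\[
\Theta=\sup_{x\ne y,\ t}\ \mathsf d(x,y,t)\,\frac{u(x,t)-u(y,t)-\eta}{|x-y|^\alpha}.
\]
By uniform continuity, $\Theta$ is finite, and it is attained if it is positive. We claim that $\Theta\le LS$ for a large universal $L$. Since $\mathsf d\ge1/4$ at the points considered in the theorem, the result then follows by letting $\eta\to0$ and $t_1\to0$.

Suppose that $\Theta>LS$, and let $(x_0,y_0,t_0)$ be a maximum point. Write
\[
\mathsf d_0=\mathsf d(x_0,y_0,t_0),\qquad r=|x_0-y_0|,\qquad a=\frac{\Theta r^\alpha}{N\mathsf d_0}.
\]
Then $Na=u(x_0,t_0)-u(y_0,t_0)-\eta\le S$. It follows that
\[
r\le r^\alpha\le\frac{\mathsf d_0}L\qquad\text{and}\qquad\frac ar\ge\frac{LS}N .
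\]
If $L\ge N/\kappa_0$, then $\kappa r/a\le\kappa_0$ and $\tau:=r^{2+q}a^{-q}\le r$. Set
\[
\tilde u(x,t)=\frac{u(y_0+rx,t_0+\tau t)-u(y_0,t_0)}a,\qquad x_*=\frac{x_0-y_0}r,\qquad M=N+\frac\eta a .
\]
Then $\tilde u(0,0)=0$ and $\tilde u(x_*,0)=M$. For $x,y\in\overline B_R$ and $t\in[-1,0]$, we have
\[
\mathsf d(y_0+rx,\,y_0+ry,\,t_0+\tau t)\ge\mathsf d_0-Rr\ge(1-R/L)\,\mathsf d_0>0 .
\]
Thus $\tilde u\in\Sk(\kappa_0)$ in a neighborhood of $\overline B_R\times[-1,0]$, by Remark \ref{scaling}. If $L$ is large enough, the definition of $\Theta$ gives
\[
\tilde u(x,t)-\tilde u(y,t)\le\frac\eta a+\frac{N|x-y|^\alpha}{1-R/L}\le M-N\big(1-|x-y|^{1/N}\big)+1 .
\]
Let $v$ and $w$ be inf-convolutions of $\tilde u$ and $M-\tilde u$, within distance $1/2$ of these functions on $\overline B_R\times[-1,0]$. They are semiconcave $\kappa_0$-grad supersolutions satisfying \eqref{H1} and \eqref{H2}. This contradicts Proposition \ref{pair}.\qed

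\section{Harnack inequalities and continuity in time}\label{further}

\subsection{A Harnack inequality on time slices}

Functions in $\Sk(\kappa)$ cannot be compared at different times. For $q=0$ they can be compared at the same time. The inequality involves a power, as in F.-Y. Wang's inequality for heat semigroups \cite{Wan}. The power is needed already for the heat equation.

\begin{theorem}\label{slice}
Let $q=0$. There are universal constants $J,C>1$ such that every $u\in\Sk(\kappa)$ in $Q_1$ with $0\le u\le1$ satisfies
\[
\sup_{B_{1/100}}u(\cdot,t)\le C\Big(\inf_{B_{1/100}}u(\cdot,t)+\kappa\Big)^{1/J}\qquad\text{for }-\tfrac18<t<0 .
\]
\end{theorem}

\begin{proof}
Let $A>1$ be a large universal constant, and let $J=1+A/\alpha$. We may assume $2J\kappa<1$. Take $\varepsilon\in(2J\kappa,1)$ and set $f=\log((u+\varepsilon)/2)\le0$. Write
\[
d=|x-y|,\qquad b=\frac1{32}-d-\frac{|x|^2}2,\qquad\sigma=t+\frac14,\qquad\varphi=A\log d+\frac A{b\sigma}.
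\]
Let $\mathcal D$ be the set of $(x,y,t)$ with $b>0$, $-\frac14<t<0$ and $f(y,t)\le f(x,t)-\log2$. On $\mathcal D$ we have $|x|<1/4$ and $|y|<1/2$, and Theorem \ref{holder} gives
\begin{equation}\label{dist}
\frac\varepsilon2\le e^{f(x,t)}\le u(x,t)-u(y,t)\le Cd^\alpha .
\end{equation}
Hence, if $\mathcal D$ is not empty, then for $\eta>0$ the function
\[
E=f(y,t)-Jf(x,t)+\varphi(x,y,t)+\eta/|t|
\]
attains its minimum on $\mathcal D$.

Suppose that $f(y,t)<f(x,t)-\log2$ at the minimum point, so that it is an interior point. Put $G=|D_y\varphi|=A/d+A/(b^2\sigma)$. Then $G\ge A$ and $G/2\le|D_x\varphi|\le2G$. Since $b,d,\sigma<1$, direct differentiation gives
\[
|D_x^2\varphi|+|D_y^2\varphi|+|\varphi_t|\le CG^2/A,
\]
with $C$ independent of $A$. The resulting test functions for $u$ at $x$ and at $y$ have gradients of norm at least $\varepsilon G/(2J)>\kappa$. Adding the two viscosity inequalities, we obtain
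\[
0\ge\lambda G^2-\frac{4\Lambda G^2}J-\Lambda\big(|D_x^2\varphi|+|D_y^2\varphi|+3G\big)-|\varphi_t|\ge\Big(\lambda-\frac CA\Big)G^2 .
\]
To justify the addition, make the minimum strict with a quartic term, replace $f(y,t)$ by $f(y,t')+j(t-t')^2$, apply Definition \ref{def} separately in $(x,t)$ and in $(y,t')$, and let $j\to\infty$. We fix $A$ so large that the last display is impossible.

Therefore $f(y,t)=f(x,t)-\log2$ at the minimum point. By \eqref{dist} and the choice of $J$, we get $E\ge-C$ there, and hence on all of $\mathcal D$. Let $\eta\to0$. For $x,y\in B_{1/100}$ and $t>-1/8$ we have $\varphi\le C$, so $f(y,t)\ge Jf(x,t)-C$ if $(x,y,t)\in\mathcal D$. If $(x,y,t)\notin\mathcal D$, the same inequality holds because $f\le0$. Exponentiate and let $\varepsilon\downarrow2J\kappa$.
\end{proof}

\subsection{Continuity in time}

If $u\in\Sk^*(\kappa)$, then every test function touching $u$ or $-u$ from below satisfies
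\begin{equation}\label{weak}
\varphi_t\ge-\Lambda\mu^q\big(|D^2\varphi|+\mu\big),\qquad\mu=\max\{\kappa,|D\varphi|\}.
\end{equation}
We will use comparison with smooth barriers in the following form. Suppose that at each point of a bounded region, $\varphi$ either violates \eqref{weak}, or has $|D\varphi|>\kappa$ and violates \eqref{super}. If $\varphi\le u$ on the parabolic boundary of the region, then $\varphi\le u$ inside. Indeed, otherwise $u-\varphi+\eta/(t_2-t)$ would have a negative interior minimum for small $\eta>0$, where $t_2$ is the final time.

\begin{theorem}\label{time}
Let $u\in\Sk^*(\kappa)$ in $Q_1$, and let $S=1+\kappa+\osc_{Q_1}u$. Then, for $(x,t),(y,s)\in Q_{1/4}$,
\[
|u(x,t)-u(y,s)|\le CS\Big(|x-y|+\big(S^q|t-s|\big)^{\frac1{2+2q}}\Big)^\alpha .
\]
\end{theorem}

\begin{proof}
Fix $(y,s)\in Q_{1/4}$ and $r\in(0,1]$. In $B_{1/4}(y)\times(s,0)$ consider
\[
\varphi(x,t)=u(y,s)-C'Sr^\alpha\Big(1+\frac{|x-y|^2}{r^2}\Big)-C''(Sr^{\alpha-2})^{1+q}(t-s).
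\]
For a large universal $C'$, we have $\varphi\le u$ at $t=s$ by Theorem \ref{holder}, and on the lateral boundary by the definition of $S$. The quantities $\mu$ and $|D^2\varphi|$ are at most $CSr^{\alpha-2}$, so $\varphi$ violates \eqref{weak} if $C''$ is large. By comparison for $u$ and for $-u$,
\[
|u(y,t)-u(y,s)|\le CSr^\alpha\big(1+S^qr^{-2-2q}(t-s)\big)\qquad\text{for }s<t<0 .
\]
If $S^q(t-s)\le1$, choose $r^{2+2q}=S^q(t-s)$. Otherwise use $|u(y,t)-u(y,s)|\le S$. Together with Theorem \ref{holder}, this gives the estimate.
\end{proof}

\subsection{The intrinsic Harnack inequality}

We follow DiBenedetto's scheme for passing from H\"older continuity to a Harnack inequality \cite{DiB}, with a barrier that needs ellipticity only where its gradient is large.

\begin{theorem}\label{harnack}
There are universal constants $\theta,C>1$ with the following property. Let $u\in\Sk^*(\kappa)$ be nonnegative in an open set $\mathcal O$. Let $u_0=u(x_0,t_0)>0$, $0<r\le1$ and $\tau=\theta r^{2+q}u_0^{-q}$. If $\overline B_{5r}(x_0)\times[t_0-\tau,t_0+\tau]\subset\mathcal O$, then
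\[
u(x_0,t_0)\le C\Big(\inf_{B_r(x_0)}u(\cdot,t_0+\tau)+\kappa r\Big).
\]
\end{theorem}

\begin{proof}
By Remark \ref{scaling}, we may assume $(x_0,t_0)=(0,0)$ and $r=u_0=1$. It suffices to show that $u(\cdot,\theta)\ge c$ in $B_1$ when $\kappa\le1$ is universally small.

\smallskip
\noindent\emph{Step 1: the barrier.}
Let $\phi(\xi)=e^{-A|\xi|^2}-e^{-A}$. For a large universal $A$, there is $c_2\in(0,1)$ such that
\[
|D\phi|\ge c_2,\qquad|D\phi|^q\big(\M^-(D^2\phi)-4\Lambda|D\phi|\big)\ge c_2\qquad\text{for }\tfrac12\le|\xi|\le1 .
\]
Fix $\nu\in(0,\frac12]$ with $\nu\sup|D\phi|<c_2$. Given $\gamma,b>0$ and $x_1\in\R^n$, consider
\[
\varphi(x,t)=b\varrho^{-\gamma}\phi(\xi),\qquad\xi=\frac{x-x_1}{\varrho},\qquad\varrho'(t)=\nu b^q\varrho^{-1-q-\gamma q},
\]
in the region where $|\xi|<1$ and $\varrho(t)\le4$. Assume $\kappa<c_2b4^{-\gamma-1}$. With $\Pi=b^{1+q}\varrho^{-\gamma(1+q)-2-q}$, we have
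\[
\varphi_t=\nu\Pi\big(|\xi||D\phi|-\gamma\phi\big).
\]
For $\frac12\le|\xi|<1$ we have $|D\varphi|>\kappa$, and the right side of \eqref{super} is at least $c_2\Pi>\varphi_t$. For $|\xi|\le\frac12$, the right side of \eqref{weak} is at least $-C\Pi$, with $C$ independent of $\gamma$ and $b$. Since $\phi\ge c$ there, we can fix a universal $\gamma$ so large that $\varphi_t<-C\Pi$ for $|\xi|\le\frac12$. So comparison applies to $\varphi$.

\smallskip
\noindent\emph{Step 2: a ball on which $u$ is large.}
Let $(x_1,t_1)$ maximize the function $(1-\max\{|x|,|t|\})^\gamma u(x,t)$ over $\overline B_1\times[-1,0]$. Put $2\sigma=1-\max\{|x_1|,|t_1|\}$ and $u_1=u(x_1,t_1)$. Then
\[
u_1\ge(2\sigma)^{-\gamma}\ge1,\qquad u\le2^\gamma u_1\quad\text{in }B_\sigma(x_1)\times(t_1-\sigma,t_1].
\]
Rescale with $r=\sigma$ and $a=u_1$, and apply Theorem \ref{holder}. We obtain a universal $c_3\in(0,1)$ such that $u(\cdot,t_1)\ge u_1/2$ in $B_{c_3\sigma}(x_1)$.

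\smallskip
\noindent\emph{Step 3: comparison.}
Take $\varrho(t_1)=c_3\sigma$ and $b=\frac12(c_3/2)^\gamma$, so that $\varphi\le u_1/2$ at time $t_1$. With $j=2+q+\gamma q$, we have
\[
\varrho(t)^j=(c_3\sigma)^j+j\nu b^q(t-t_1),\qquad j\nu b^q\le\tfrac12\,j\,2^{2-j}\le1 .
\]
Define $\theta$ by $j\nu b^q\theta=3^j$. Then $\theta>1$ and $3\le\varrho(\theta)\le4$. Since $\varphi=0\le u$ where $|\xi|=1$, comparison gives $u\ge\varphi$ up to time $\theta$. For $x\in B_1$ and $t=\theta$ we have $|\xi|\le2/3$, and so $u(x,\theta)\ge c$.
\end{proof}

\section{Applications}\label{appl}

\subsection{Evolution models with gradient activation}

Let $F(x,t,X)$ be $(\lambda,\Lambda)$-elliptic in $X$, with $F(x,t,0)=0$ and $\Lambda\ge1$, and let $f$ be bounded. None of the estimates below depends on the continuity of $F$ or $f$ in $(x,t)$. The model of \cite{AST} has two natural parabolic versions. The first is
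\[
(|Du|-\kappa)_+^q\big(u_t-F(x,t,D^2u)\big)=f\qquad\text{in }\{|Du|>\kappa\}.
\]
Its solutions belong to the class $\Sk(\kappa+1+\|f\|_\infty)$ with exponent $0$. So Theorem \ref{holder} holds for them with constants independent of $q$. The second is
\begin{equation}\label{second}
u_t-(|Du|-\kappa)_+^qF(x,t,D^2u)=f .
\end{equation}
Put $\kappa'=2\kappa+\|f\|_\infty^{1/(1+q)}$, and replace $\lambda$ by $2^{-q}\lambda$. If \eqref{second} holds in $\{|Du|>\kappa\}$, then $u\in\Sk(\kappa')$ and Theorem \ref{holder} applies. If it holds in the whole cylinder, then $u\in\Sk^*(\kappa')$, and Theorems \ref{time} and \ref{harnack} apply as well.

\subsection{Stationary solutions and equations without a threshold}

A function in $\Sk(\kappa)$ that does not depend on time belongs to $\Sk^*(\kappa)$, because every test function has $\varphi_t=0$ at the touching point. So the H\"older estimate and the Harnack inequality of \cite{IS} follow from Theorems \ref{holder} and \ref{harnack}. For equations that hold everywhere, Theorems \ref{time} and \ref{harnack} give new proofs of H\"older continuity and of a forward Harnack inequality. These results are due to Krylov and Safonov \cite{KS} for $q=0$, and to Arya and Julin \cite{AJ} for $q>0$.

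\subsection{A fast front}\label{sharp}

Theorems \ref{time} and \ref{harnack} are false in $\Sk(\kappa)$, as functions of $t$ alone show. The uniform continuity of $(|Du|-\kappa)_+$, proved in \cite{AST} for the stationary model, also has no counterpart in this class, even on a time slice and for the heat equation.

Let $\phi(s)=s-1+e^{-s}$ for $s\ge0$, and $\phi(s)=0$ for $s\le0$. For $a\ge2$, define
\[
u(x,t)=at+a^{-1}\phi\big(a(x_1-at)\big).
\]
This function is $C^1$, and $|u|\le2$ in $Q_1$. It solves $u_t=\Delta u$ in $\{x_1>at\}$, which is exactly the set $\{Du\ne0\}$. The flat part of the graph rises with speed $a$, while at a fixed distance ahead of the front $u_t\to0$ as $a\to\infty$. At time $t=-1/(4a)$, the slope $|Du|$ goes from $0$ to $1-e^{-1}>1/2$ across a layer of width $1/a$ next to $\{x_1=-1/4\}$. Hence the functions $(|Du|-\frac12)_+$ have no common modulus of continuity in space.

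\end{document}
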